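\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\Id}{\mathit{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dd}{div\,div}
\newcommand{\step}[2]{\par\medskip\noindent{\em Step #1. #2.}\par\nopagebreak\smallskip\noindent\ignorespaces}

\begin{document}

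\title[Equilibria of thin elastic plates]
{Equilibria of thin elastic plates\\ need not converge to equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A rectangular plate of thickness $h$ is clamped along one edge and carries a
smooth dead load. We show that stationary points of the three-dimensional
energy, with elastic energy of order $h^2$ per unit thickness, can converge to
an isometric immersion which is not stationary for Kirchhoff's functional. The
same happens at every scaling $h^\beta$ with $2<\beta<4$, so the known
convergence theorems for $\beta\ge4$ are sharp. For Kirchhoff's theory the
failure occurs even along local minimizers, for isotropic materials with any
nonzero Poisson ratio. In that example boundary layers at the free edges give
the plate a curvature of order $h^{1/5}$. This curvature vanishes in the limit,
but it carries a load that the limiting plate cannot carry. The proofs use a
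reflection symmetry, the rigidity estimate relative to a cylinder, and a
one-sided estimate for approximate solutions of the Gauss equation.
\end{abstract}

\maketitle

\section{Introduction and main results}

Theories of rods and plates are meant to predict the equilibria of thin
three-dimensional bodies. Their derivation by $\Gamma$-convergence justifies
them for absolute minimizers, but many observed states are only local
minimizers, and others are saddle points. Mora, M\"uller, and Schultz
\cite{MMS} therefore asked whether all low-energy stationary points converge to
stationary points of the limit theory. They formulated the question for plates
in the bending regime, and answered it positively for the analogous reduction
from a planar strip to a curve. We show here that for plates the answer is
negative, even if only stable equilibria are admitted.

We begin with the variational setting. Let
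$$
S=(0,1){\times}(-\tfrac12,\tfrac12),\qquad
\Gamma=\{0\}{\times}(-\tfrac12,\tfrac12),\qquad
\Omega=S{\times}(-\tfrac12,\tfrac12),
$$
and put $\iota(x)=(x_1,x_2,0)$ and $\nabla_h=(\p_1,\p_2,\frac1h\p_3)$. After
rescaling the thickness to one, the deformations of a plate clamped along
$\Gamma$ form the class
$$
\A^h=\{y\in W^{1,2}(\Omega;\R^3):\ y(0,x_2,x_3)=(0,x_2,hx_3)\}.
$$
Given $\beta\ge2$ and a load $g:S\to\R^3$, we set $a_h=h^{\beta/2-1}$ and
$$
I^h(y)=\frac1{h^2}\int_\Omega W(\nabla_hy)\,dx,\qquad
J^h(y)=I^h(y)-a_h\int_\Omega g\cdot(y-\iota)\,dx .
$$
Thus $h^2J^h$ is the total energy per unit thickness, and $I^h\le Ca_h^2$ means
that the elastic energy is $O(h^\beta)$. For $\beta>2$ the load is taken
parallel to $e_3$. We impose the following conditions on the stored energy:
\begin{align}
&W(RFR')=W(F)\quad\text{for all }R,R'\in SO(3),\label{H1}\\
&W(\Id)=0,\qquad W(F)\ge c\,\dist^2(F,SO(3)),\quad c>0,\label{H2}\\
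&W\text{ is }C^3\text{ near }SO(3),\text{ and }DW\text{ exists and is globally Lipschitz},\label{H3}\\
&W\text{ is quasiconvex}.\label{H4}
\end{align}
These include all the hypotheses of \cite{MMS}. Examples are given in
Proposition~\ref{prop:W}. With $\LL=D^2W(\Id)$ we have
$q_3(F):=\LL F:F=2\mu|\sym F|^2+\lambda(\tr F)^2$, and the Poisson ratio
$\nu=\lambda/(2\lambda+2\mu)$ lies in $(-1,\frac12)$. We choose units in which
the bending stiffness $\mu(\lambda+\mu)/(3\lambda+6\mu)$ equals one. If $F''$
denotes the upper left $2{\times}2$ block of $F$, then
\begin{equation}\label{q2}
q_2(A):=\tfrac1{12}\min_{F''=A}q_3(F)=|\sym A|^2+2\nu\det\sym A .
\end{equation}
The minimum is attained at $F=\diag(A,-\gamma\tr A)$, where
$\gamma=\lambda/(\lambda+2\mu)$.

The $\Gamma$-limits of $a_h^{-2}J^h$ were found by Friesecke, James, and
M\"uller \cite{FJM02,FJM06}. For $\beta=2$ one obtains Kirchhoff's functional
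\begin{gather*}
J_2(u)=\int_S\tfrac12|\nabla^2u|^2-g\cdot(u-\iota),\\
\A_2=\{u\in W^{2,2}(S;\R^3):\ \nabla u^T\nabla u=\Id,\ \
u=\iota\text{ and }\nabla u=\nabla\iota\text{ on }\Gamma\},
\end{gather*}
and for $2<\beta<4$ its geometrically linear version
\begin{gather*}
J_\beta(v)=\int_S\tfrac12|\nabla^2v|^2-g_3v,\\
\A_\beta=\{v\in W^{2,2}(S):\ \det\nabla^2v=0,\ \
v=0\text{ and }\nabla v=0\text{ on }\Gamma\}.
\end{gather*}
The exponent $\beta=4$ gives the von K\'arm\'an theory, and $\beta>4$ the linear
theory.

Convergence of equilibria was extended from strips to rods by Mora and M\"uller
\cite{MM}. For plates it was proved by M\"uller and Pakzad \cite{MP} when
$\beta=4$, and by Mora and Scardia \cite{MS} for all $\beta\ge4$ under physical
growth conditions. Shells and incompressible plates in the von K\'arm\'an regime
are treated in \cite{Le,LL}; see \cite{Mi,Mo} for perturbative approaches. The
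range $2\le\beta<4$ is recorded as open in \cite{MS}, even for $DW$ of linear
growth, and to our knowledge it has remained so.

A stationary point of $J^h$ is a map $y\in\A^h$ at which the first variation
vanishes for all test functions in $W^{1,2}$ that are zero on $\{x_1=0\}$.
Following Hornung \cite{Ho14} (see also \cite{HRS}), we call $w\in\A_\beta$
stationary for $J_\beta$ if $\frac{d}{d\tau}J_\beta(w_\tau)|_{\tau=0}=0$ for
every differentiable family $(w_\tau)_{|\tau|<1}\subset\A_\beta$ with $w_0=w$.
In our examples this condition is violated by a family which is $C^\infty$ in
$(\tau,x)$, so the precise notion of differentiability plays no role.

For $\kappa_0\in C_c^\infty(0,1)$ put $\theta_0(x_1)=\int_0^{x_1}\kappa_0$. By
the cylinder with curvature $\kappa_0$ we mean the element of $\A_\beta$ given by
$$
\int_0^{x_1}(\cos\theta_0,0,\sin\theta_0)+x_2e_2\quad(\beta=2),\qquad
\int_0^{x_1}\theta_0\quad(\beta>2).
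$$
Our first result covers the whole open range.

\begin{theorem}\label{thm:1}
Assume \eqref{H1}--\eqref{H4}. Let $2\le\beta<4$, let
$\kappa_0\in C_c^\infty(0,1)$, and let $w_0$ be the cylinder with curvature
$\kappa_0$. There are a load $g\in C^\infty(\overline S;\R^3)$, independent of
$h$, and stationary points $y^{(h)}$ of $J^h$ such that, as $h\to0$,
\begin{gather*}
h^{-\beta}\int_\Omega W(\nabla_hy^{(h)})\,dx\to\frac12\int_0^1\kappa_0^2,\\
y^{(h)}\to w_0\quad(\beta=2),\qquad
\frac1{a_h}\int_{-1/2}^{1/2}y_3^{(h)}dx_3\to w_0\quad(\beta>2)
\qquad\text{in }W^{1,2},
\end{gather*}
and $w_0$ is not stationary for $J_\beta$.
\end{theorem}

These equilibria are found in a symmetry class, and one might hope to restore
convergence by asking for stability. The second result rules this out. Let
$$
g_*=\min\Big\{\int_0^1(f')^2:\ f(0)=0,\ \int_0^1(1-x_1)f^2=1\Big\},\qquad
P(x_1)=g_*(1-x_1).
$$
The number $g_*$ is the weight at which an upright column starts to buckle
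\cite{Gr}. The minimizers are multiples of one smooth function $\vartheta$, which
we normalize so that
\begin{equation}\label{mode}
-\vartheta''=P\vartheta,\quad\vartheta(0)=\vartheta'(1)=0,\quad
\int_0^1P\vartheta^2=1,\quad\vartheta'>0\text{ on }[0,1).
\end{equation}

\begin{theorem}\label{thm:2}
Assume \eqref{H1}--\eqref{H4}, $\nu\ne0$, and $\beta=2$. Let
$\Phi\in C_c^\infty(S)$ be nonnegative and not identically zero, and let
$$
g=-g_*e_1-\p_{22}\Phi\,e_3 .
$$
For all small $h$ the functional $J^h$ has a local minimizer $y^{(h)}\in\A^h$,
with respect to the $L^2$ norm, such that $I^h(y^{(h)})\le Ch^{2/5}$ and
\begin{equation}\label{amp}
\Big\|\int_{-1/2}^{1/2}y^{(h)}_3dx_3-s_h\int_0^{x_1}\vartheta\,\Big\|_{W^{1,2}(S)}
\le Ch^{2/5},\qquad C^{-1}h^{1/5}\le s_h\le Ch^{1/5}.
\end{equation}
The $y^{(h)}$ are stationary points of $J^h$ and converge in $W^{1,2}$ to $\iota$,
and $\iota$ is not stationary for $J_2$.
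\end{theorem}

\begin{remark}
In the construction of these local minimizers, \eqref{H4} and the global part of
\eqref{H3} serve only to make $I^h$ weakly lower semicontinuous. The
construction therefore applies equally to lower semicontinuous energies for
which $W(F)\to\infty$ as $\det F\to0$.
\end{remark}

\begin{remark}
On other domains, convergence already fails under uniform gravity; see
Remark~\ref{rem:annulus}.
\end{remark}

\begin{remark}
All our limits contain a planar region. Such regions are known to be degenerate
for the bending of flat surfaces \cite{Ho13}. Hornung, Rumpf, and Simon
\cite[Section~2]{HRS} show, for symmetric loads, that a cylinder which is
stationary among cylinders is stationary for $J_2$ if its curvature is nonzero
almost everywhere. We do not decide whether a limit of three-dimensional
equilibria with nowhere vanishing curvature must be stationary.
\end{remark}

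For a strip, the resultant force across a section is determined by the load, and
this is essential in \cite{MMS}. A plate can carry much larger membrane stresses,
and these balance a transverse load as soon as there is a little curvature. The
effect is familiar in mechanics as curvature-induced rigidity \cite{Pi,TBNV}. A
load of the form $\p_{22}\Phi\,e_3$ detects it: such a load does no work on
surfaces ruled in the direction $x_2$, but it does work on oblique folds of the
flat plate. In Section~\ref{sec:sym} we suppress the oblique folds by a
reflection symmetry. The principle of symmetric criticality \cite{Pal} holds for
$J^h$, and it fails for $J_\beta$.

In Theorem~\ref{thm:2} the plate suppresses these folds by itself. At the
critical weight, a cylinder of amplitude $s$ has Kirchhoff energy of order $s^4$.
If $\nu\ne0$, the classical boundary layer at the free edges \cite{La,ESK} is
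expected to lower this by an amount of order $h^{1/2}s^{3/2}$, which selects
$s\sim h^{1/5}$. To confirm this we need a lower bound for the three-dimensional
energy which is accurate to order $s^4$. It is prepared in Section~\ref{sec:cyl}.
We then show in Section~\ref{sec:stab} that so small a curvature keeps the
transverse load from lowering the energy at that order. The key estimate is
Lemma~\ref{lem:lock}.

\section{Deformations close to a cylinder}\label{sec:cyl}

We work with sequences $h\to0$ and usually drop the index $h$. The symbols $O_p$
and $o_p$ refer to the $L^p$ norm. For a function $f$ on $\Omega$ we write
$$
\bar f=\int_{-1/2}^{1/2}f\,dx_3,\qquad\hat f=12\int_{-1/2}^{1/2}x_3f\,dx_3 .
$$
Integrals without an indicated domain are over $S$. For $s\ge0$ put
$\theta=s\vartheta$, $\kappa=\theta'$, and
$$
t=(\cos\theta,0,\sin\theta),\quad n=(-\sin\theta,0,\cos\theta),\quad
R=(t\,|\,e_2\,|\,n),\quad u_s=\int_0^{x_1}t+x_2e_2 .
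$$
Thus $t'=\kappa n$ and $n'=-\kappa t$. The thickened cylinder
$Y=u_s+hx_3n+\frac\gamma2h^2x_3^2\kappa n$ satisfies
\begin{equation}\label{gradY}
\nabla_hY=R(\Id+hx_3\kappa B)+O_\infty(h^2s),\qquad B=\diag(-1,0,\gamma),
\end{equation}
and in our units $\LL B=-12\diag(1,\nu,0)$. We compare a deformation $y\in\A^h$
with $Y$ by means of
$$
H=\nabla_hy\,(\nabla_hY)^{-1},\qquad
\E=\frac1{h^2}\int_\Omega\dist^2(H,SO(3))\,dx,
$$
and of the functions $z=\bar y-u_s$ and $d=\hat y/h-n$, which vanish on $\Gamma$.

\begin{proposition}\label{prop:red}
Let $h\to0$, $s\to0$, and $y\in\A^h$. Suppose that $\E\le\delta^2$ and
$h\le\delta\le h^\alpha$ for a fixed $\alpha>0$, and put $r=h^{9/10}$. For small
$h$ there are $Q:S\to SO(3)$, $G:\Omega\to\R^{3\times3}$, and $v:S\to\R^3$ with
the following properties, where $X=Q-\Id$ and $\zeta=n\cdot v$. The constants
depend only on $W$.

{\rm(a)} We have $\|X\|_{W^{1,2}}\le C\delta$, $\|G\|_{L^2}\le C$, and
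\begin{gather}
\nabla_hy=QR\,(\Id+hx_3\kappa B+h\delta G),\label{dec}\\
\nabla z=X\nabla u_s+O_2(h\delta),\quad d=Xn+O_2(h\delta),\quad
\p_jd=X\p_jn+\delta QR\hat Ge_j\ \ (j=1,2).\label{mom}
\end{gather}

{\rm(b)} We have $\|v\|_{W^{2,2}}\le C$, $\|v-\zeta e_3\|_{W^{2,2}}\to0$, and
$$
\|z-\delta v\|_{W^{1,2}}\le Cr\delta,\qquad
\|(v_1,v_2)\|_{W^{1,2}}\le C(s+\delta+r).
$$
Every weak $W^{2,2}$ limit of $\zeta$ vanishes on $\Gamma$ together with its
gradient.

{\rm(c)} There are matrix fields with $\|F_1\|_{L^1}\le Cr\delta$ and
$\|F_2\|_{L^2}\le C(h+sr)$ such that
\begin{equation}\label{gauss}
\kappa\,\p_{22}\zeta+\delta\sum_{i=1}^3\det\nabla^2v_i=\dd(F_1+F_2)
\quad\text{in }\mathcal D'(S).
\end{equation}

{\rm(d)} With
$\mathcal R=\max\{c\,\E,\ \frac12\delta^2\int q_2(\nabla^2\zeta)\}$ and a suitable
$c>0$,
$$
I^h(y)\ge\frac12\int\kappa^2-\delta\int\kappa\,(\hat G_{11}+\nu\hat G_{22})
+\mathcal R-Chs^3-o(\delta^2).
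$$
\end{proposition}

\noindent{\em Proof.}
\step1{Rotation and strain}
The rigidity theorem \cite[Theorem~3.1]{FJM02} states that on a bounded Lipschitz
domain every $f\in W^{1,2}$ satisfies
$\|\nabla f-Q_0\|_{L^2}\le C\|\dist(\nabla f,SO(3))\|_{L^2}$ for some
$Q_0\in SO(3)$. The constant is invariant under dilations and uniform over
uniformly bi-Lipschitz equivalent domains; see also \cite{FJM06}. We use it as in
those papers, but with $Y$ as the reference configuration.

Divide $S$ into congruent squares $S_a$ with side in $[h,2h]$, and let $S'_a$ be
the rectangle formed by $S_a$ and its neighbours. Since
$|\nabla_hY-\Id|\le Cs$, the sets $Y(S'_a{\times}(-\frac12,\frac12))$ are uniformly
bi-Lipschitz equivalent to a cube of side $h$. Applying the theorem there to
$y\circ Y^{-1}$, we find rotations $Q_a$ with
$$
\int_{S'_a\times(-\frac12,\frac12)}|H-Q_a|^2\le Ch^2\E_a,\qquad
\sum_a\E_a\le C\delta^2 .
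$$
Hence $|Q_a-Q_b|^2\le C(\E_a+\E_b)$ for neighbouring squares. Interpolate the
$Q_a$ by a partition of unity at scale $h$. The resulting map is uniformly within
$C\delta$ of $SO(3)$, and its projection $Q$ onto $SO(3)$ satisfies
$$
\|H-Q\|_{L^2}\le Ch\delta,\qquad
\|\nabla Q\|_{L^2}+h\|\nabla Q\|_{L^\infty}\le C\delta .
$$
By \eqref{gradY}, equation \eqref{dec} defines a field $G$ which is bounded in
$L^2$. The first and third relations in \eqref{mom} are the moments of the first
two columns of \eqref{dec}. The second follows from the third column, because
$\hat y=\int6(\frac14-x_3^2)\p_3y\,dx_3$.

Let $X_0$ be the mean of $X$, so that $X-X_0=O_2(\delta)$. The function $z-X_0u_s$
has gradient $O_2(\delta)$ and trace $-x_2X_0e_2$ on $\Gamma$. Therefore
$|X_0e_2|\le C\delta$. Poincar\'e's inequality for $d$ gives
$\|Xn\|_{L^2}\le C\delta+Cs\|X\|_{L^2}$. As $Qt=Qe_2\times Qn$, we conclude that
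$\|X\|_{L^2}\le C\delta$, which completes (a). Moreover
$\|\nabla Q\|_{L^p}\le C\delta h^{2/p-1}\to0$ if $p>2$ is close to $2$. Thus
$Q\to\Id$ uniformly.

\step2{The regularized midsurface}
Fix $\varphi\in C_c^\infty(S)$ with $\varphi\ge0$ and $\int\varphi=1$. Since $S$ is
convex, we may define
$$
\M f(x)=\int_Sf\big((1-r)x+r\xi\big)\varphi(\xi)\,d\xi,\qquad x\in S.
$$
This is a convolution followed by a dilation. It satisfies
$\nabla\M f=(1-r)\M\nabla f$ and
$$
\|\M f-f\|_{L^2}\le Cr\|\nabla f\|_{L^2},\quad
\|\nabla\M f\|_{L^2}\le\frac Cr\|f\|_{L^2},\quad
\|\M f\|_{L^2}\le\frac Cr\|f\|_{L^1}.
$$
Set $v=\M z/\delta$. The first relation in \eqref{mom} gives
$\|z-\delta v\|_{W^{1,2}}\le Cr\delta$. The matrices $K^k=\M(\p_kQ)/\delta$ are
bounded in $L^2$. They are skew-symmetric up to $o_2(1)$, because $Q^T\p_kQ$ is
skew-symmetric and $Q\to\Id$ uniformly. Since $h/r\to0$ and $s\to0$, it follows
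from \eqref{mom} that for $j,k\in\{1,2\}$
$$
\p_{jk}v_i=K^k_{ij}+o_2(1),\qquad\M\hat G_{jk}=K^k_{j3}+o_2(1).
$$
For $i,j,k\in\{1,2\}$ the array $\p_{jk}v_i$ is thus symmetric in $(j,k)$ and, up to
$o_2(1)$, skew-symmetric in $(i,j)$. Hence it is $o_2(1)$. For $i=3$ we obtain
\begin{equation}\label{MG}
\M\hat G''=-\nabla^2v_3+o_2(1)=-\nabla^2\zeta+o_2(1).
\end{equation}

For all vectors $a,b$ we have
\begin{equation}\label{rot}
Xa\cdot b+a\cdot Xb=-Xa\cdot Xb .
\end{equation}
So $\sym X=O_2(\delta^2)$ by Sobolev's inequality. Korn's inequality and
\eqref{mom} then give $\|(z_1,z_2)\|_{W^{1,2}}\le C(s+\delta)\delta$. This proves the
estimates in (b). If $\zeta\rightharpoonup\zeta_\infty$, then by \eqref{mom} and
\eqref{rot} we have $z_3/\delta\rightharpoonup\zeta_\infty$ and
$(d_1,d_2)/\delta\rightharpoonup-\nabla\zeta_\infty$ in $W^{1,2}$. The boundary
conditions follow.

\step3{The Gauss equation}
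For a symmetric matrix field $E$ put
$\mathcal CE=\p_{22}E_{11}+\p_{11}E_{22}-2\p_{12}E_{12}=\dd\cof E$. Then
\begin{equation}\label{weakdet}
\mathcal C(\nabla f\otimes\nabla f)=-2\det\nabla^2f\qquad\text{for }f\in W^{2,2}(S).
\end{equation}
Let $L=\sym(\nabla u_s^T\nabla z)$. Its entries are $L_{11}=t\cdot\p_1z$,
$L_{22}=\p_2z_2$, and $2L_{12}=t\cdot\p_2z+\p_1z_2$. Hence, in distributions,
\begin{equation}\label{L}
\mathcal CL=-\p_{22}(\kappa\,n\cdot z),\qquad
\p_{22}(t\cdot z)=2\p_2L_{12}-\p_1L_{22}.
\end{equation}
Since $\nabla\bar y=Q\nabla u_s+O_2(h\delta)$,
$$
2L+\nabla z^T\nabla z=\nabla\bar y^T\nabla\bar y-\Id=O_2(h\delta)+O_1(h^2\delta^2).
$$
By (b) we have $\nabla z^T\nabla z=\delta^2\nabla v^T\nabla v+O_1(r\delta^2)$ and
$\kappa\,n\cdot z=\delta\kappa\zeta+O_2(sr\delta)$. Applying $\mathcal C$ and
dividing by $-2\delta$ gives \eqref{gauss}.

\step4{The lower bound}
Let $W$ be $C^3$ on the closed ball of radius $2\rho$ about $\Id$. Put
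$W_*(V)=W(\Id+V)$ if $|V|\le\rho$, and $W_*(V)=\frac c2\dist^2(\Id+V,SO(3))$
otherwise, with $c$ from \eqref{H2}. For $|U|\le\rho$ and all $V$,
$$
W(\Id+U+V)\ge\tfrac12q_3(U)+\LL U:V+W_*(V)-C|U|(|U|^2+|V|^2).
$$
For $|V|\le\rho$ this holds because the gradient of $W(\Id+F)-\frac12q_3(F)$ is
$O(|F|^2)$. For $|V|>\rho$ it follows from \eqref{H2} and
$|U|^2+|U||V|\le C|U||V|^2$. Taking $U=hx_3\kappa B$ and $V=h\delta G$, we see that
(d) reduces to
$$
h^{-2}\int_\Omega W_*(h\delta G)\ge\mathcal R-o(\delta^2).
$$

By \eqref{gradY} and \eqref{dec},
$\dist(H,SO(3))\le\dist(\Id+h\delta G,SO(3))+Ch^2s(1+|G|)$. This gives the lower
bound $c\,\E-o(\delta^2)$. For the other bound, let $G^\flat=G$ where $|G|\le1/h$
and $G^\flat=0$ elsewhere. Then $\|G-G^\flat\|_{L^1}\le Ch$, and so
$\|\M(\hat G-\hat G^\flat)\|_{L^2}\le Ch/r\to0$. We use in turn Taylor's formula,
the orthogonal projection onto functions linear in $x_3$, and Jensen's inequality
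for $\M$:
\begin{align*}
\frac1{h^2\delta^2}\int_\Omega W_*(h\delta G)
&\ge\frac12\int_\Omega q_3(G^\flat)-o(1)
\ge\frac12\int q_2\big((\hat G^\flat)''\big)-o(1)\\
&\ge\frac12\int q_2(\M\hat G'')-o(1).
\end{align*}
Now \eqref{MG} completes the proof. \qed

\section{Symmetry and flat regions}\label{sec:sym}

In this section we prove Theorem~\ref{thm:1}. To treat all exponents together, we
write $w^\perp=w_3$ if $\beta=2$ and $w^\perp=w$ if $\beta>2$.

\step1{Choice of the load}
Fix $l\in(0,1)$ such that $\kappa_0=0$ on $(0,l)$, and consider the triangle
$\Delta=\{x\in S:\ x_1+2|x_2|<1\}$. Let $\Phi\in C_c^\infty(\Delta\cap\{x_1<l\})$ be
nonnegative, even in $x_2$, and not identically zero. Set
$$
g=\p_1^4w_0-\p_{22}\Phi\,e_3\quad(\beta=2),\qquad
g=(\p_1^4w_0-\p_{22}\Phi)\,e_3\quad(\beta>2).
$$
The only nonzero second derivative of $w_0$ is $\p_{11}w_0$, and it vanishes near
$x_1=0$ and $x_1=1$. Integration by parts therefore gives
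\begin{equation}\label{calib}
J_\beta(w)-J_\beta(w_0)=\frac12\int|\nabla^2(w-w_0)|^2+\int\Phi\,\p_{22}w^\perp
\qquad\text{for all }w\in\A_\beta .
\end{equation}

\step2{The cylinder is not stationary}
Choose $x^*$ with $\Phi(x^*)>0$, and let $\xi=(\cos\alpha,\sin\alpha)$ with
$\alpha>0$ small. Let $f\in C^\infty(\R)$ be nondecreasing and zero near $-\infty$,
with $f'(x^*\cdot\xi)>0$. We take $\supp f'$ to be so short an interval that the
strip $\{x\in\overline S:\ x\cdot\xi\in\supp f'\}$ lies in $\{0<x_1<l\}$. For
$\beta>2$ put $w_\tau=w_0+\tau\int_{-\infty}^{x\cdot\xi}f$. The Hessians of the two
summands have rank at most one and disjoint supports, so $w_\tau\in\A_\beta$. For
$\beta=2$ put
$$
w_\tau=\iota+\int_{-\infty}^{x\cdot\xi}
\big((\cos(\tau f)-1)\,\xi,\ \sin(\tau f)\big)\qquad\text{on }\{x_1<l\}.
$$
Near $x_1=l$ this isometric immersion is a rigid motion applied to $\iota$. We
extend it to $S$ by applying the same rigid motion to $w_0$, and obtain
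$w_\tau\in\A_2$. In both cases \eqref{calib} yields
\begin{equation}\label{slope}
\frac{d}{d\tau}J_\beta(w_\tau)\Big|_{\tau=0}=\sin^2\alpha\int\Phi(x)f'(x\cdot\xi)\,dx>0 .
\end{equation}

\step3{Symmetric competitors}
We claim that
\begin{equation}\label{invisible}
w\in\A_\beta,\quad w^\perp\text{ even in }x_2
\qquad\Longrightarrow\qquad\p_2w^\perp=0\text{ in }\Delta .
\end{equation}
(For a related criterion for symmetric isometries to be cylindrical, see
\cite[Section~5]{HRS}.) If $\beta=2$, then $\nabla^2w_i=N_iA$, where $N$ is the
normal and $A$ the second fundamental form, and $\det A=0$; see \cite{Pak}. Thus
$\det\nabla^2w^\perp=0$ in all cases. By the boundary conditions, the extension of
$w^\perp$ by zero to $S'=(-1,1){\times}(-\frac12,\frac12)$ is in $W^{2,2}(S')$.

We use the developability theorem of Kirchheim and Pakzad \cite{Ki,Pak}: a
function in $W^{2,2}(S')$ with vanishing Hessian determinant is $C^1$ in $S'$, and
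for each $x\in S'$ its gradient is constant either near $x$ or on the
intersection of $S'$ with some line through $x$. The continuous function
$\p_2w^\perp$ vanishes on $\{x_1=0\}$ and on $\{x_2=0\}$. Every line through a point
of the open right triangle $\Delta^+=\Delta\cap\{x_2>0\}$ meets one of its legs at
a point of $S'$. Hence $\p_2w^\perp$ is locally constant at every point of
$\Delta^+$ where it is nonzero. A nonzero level set is then open and closed in
$\Delta^+$. It cannot be all of $\Delta^+$, by continuity at the legs, so it is
empty. This proves \eqref{invisible}.

\step4{The three-dimensional equilibria}
Let $\Theta=\diag(1,-1,1)$, and call $y$ symmetric if $y(x)=\Theta y(\Theta x)$.
Since $-\Theta\in SO(3)$ and $g$ is symmetric, $J^h$ is invariant under
$y\mapsto\Theta y(\Theta\,\cdot)$. By \eqref{H2}--\eqref{H4} it is coercive, weakly
lower semicontinuous, and G\^ateaux differentiable on $\A^h$. Let $y^{(h)}$
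minimize it among symmetric deformations. By invariance, the first variation at
$y^{(h)}$ takes the same value on a test function and on its symmetric part. It
therefore vanishes on all test functions, and $y^{(h)}$ is stationary.

Comparison with $(x_1,x_2,hx_3)$ gives $J^h(y^{(h)})\le0$. By \eqref{H2} and
Poincar\'e's inequality, this implies $I^h(y^{(h)})\le Ca_h$. Next apply
Proposition~\ref{prop:ansatz} to the isometric cylinder with curvature
$a_h\kappa_0$, with $M=M'=Ca_h$. The resulting deformation is symmetric, so
\begin{equation}\label{limsup}
\limsup_{h\to0}a_h^{-2}J^h(y^{(h)})\le J_\beta(w_0).
\end{equation}

\step5{Passage to the limit}
Let first $\beta=2$. Since $I^h(y^{(h)})$ is bounded, the compactness and lower
bound theorems \cite[Theorems~4.1 and~6.1]{FJM02} give a subsequence and an
isometric immersion $w\in W^{2,2}$, with normal $N$, such that
$\nabla_hy^{(h)}\to(\nabla w\,|\,N)$ in $L^2$ and
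$\liminf I^h(y^{(h)})\ge\frac12\int|\nabla^2w|^2$. As shown there,
$\nabla_hy^{(h)}$ differs by $O_2(h)$ from a field independent of $x_3$. Hence
$\hat y^{(h)}/h$ is bounded in $W^{1,2}$. It converges to $N$ and equals $e_3$ on
$\Gamma$. We conclude that $y^{(h)}\to w$ in $W^{1,2}$ with $w\in\A_2$.

For $\beta>2$ we apply Proposition~\ref{prop:red} with $s=0$ and
$\delta=\E^{1/2}+a_h$, noting that $h\le\delta\le Ca_h^{1/2}$. From
$J^h(y^{(h)})\le0$ and $z=O_2(\delta)$ we get $\E\le CI^h(y^{(h)})\le Ca_h\delta$, and
thus $\delta\le Ca_h$. Along a subsequence, $(\delta/a_h)\zeta\rightharpoonup w$ in
$W^{2,2}$ and $\bar y_3^{(h)}/a_h\to w$ in $W^{1,2}$. Since $\beta<4$, we have
$h/\delta\to0$. Dividing \eqref{gauss} by $\delta$ and using \eqref{weakdet}, we
obtain $\det\nabla^2w=0$. So $w\in\A_\beta$ by (b), and (d) gives
$\liminf a_h^{-2}I^h(y^{(h)})\ge\frac12\int q_2(\nabla^2w)=\frac12\int|\nabla^2w|^2$.

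In both cases $w^\perp$ is even in $x_2$, and by \eqref{limsup}
$$
J_\beta(w)\le\liminf a_h^{-2}J^h(y^{(h)})\le J_\beta(w_0).
$$
By \eqref{calib} and \eqref{invisible}, $w=w_0$. Hence the whole family converges
and $a_h^{-2}J^h(y^{(h)})\to J_\beta(w_0)$. The load terms converge, and therefore
so do the elastic energies. \qed

\begin{remark}\label{rem:annulus}
Let $\beta=2$ and $g=-e_3$, and replace $S$ by a circular annulus clamped along its
inner circle. Minimizers of $J^h$ among axisymmetric deformations are stationary,
as in Step~4. As in Step~5, they subconverge to a clamped isometric immersion $w$
whose third component is a radial function $f$. The equation $\det\nabla^2w_3=0$
reads $f'f''=0$, and the boundary condition forces $f=0$. Hence $w=\iota$. But
$\iota$ is not stationary, because folding down the part beyond a chord which
misses the hole lowers $J_2$ at first order.
\end{remark}

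\section{Boundary layers and stability}\label{sec:stab}

The equation in the next lemma describes a nearly developable perturbation, of
relative size $\tau$, of a cylinder with curvature $k$. In the limit the
perturbation has the form $a(x_1)+x_2b(x_1)$, whose Hessian determinant is
$-(b')^2\le0$. The lemma shows that this sign holds before the limit is taken, up
to an error $o(\tau)$, although only a $W^{2,2}$ bound is assumed.

\begin{lemma}\label{lem:lock}
Let $k\in C^\infty(0,1)$ be positive. Let $\tau\to0^+$, and let $\zeta=\zeta^{(\tau)}$
be bounded in $W^{2,2}(S)$ and satisfy
\begin{equation}\label{lockeq}
k(x_1)\,\p_{22}\zeta+\tau\det\nabla^2\zeta=\dd F,\qquad\|F\|_{L^1}\le C\tau^3 .
\end{equation}
Then, for every nonnegative $\phi\in C_c^\infty(S)$,
$$
\limsup_{\tau\to0}\frac1\tau\int\phi\det\nabla^2\zeta\le0 .
$$
\end{lemma}

The proof is given in Section~\ref{sec:aux}.

\begin{proof}[Proof of Theorem~\ref{thm:2}]
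Put $\eps=h^{1/5}$. Integrating the weight by parts, we write $J^h=J_0^h+T$, where
$$
J_0^h(y)=I^h(y)+\int P\,(\p_1\bar y_1-1),\qquad T(y)=\int\p_{22}\Phi\;\bar y_3 .
$$
We measure the amplitude of a deformation by $m(y)=\int P\vartheta\,\p_1\bar y_3$.
The functionals $J_0^h-I^h$, $T$, and $m$ are continuous on $\A^h$ for the $L^2$
norm; for $m$, note that $P\vartheta$ vanishes at both endpoints. By \eqref{mode},
\begin{equation}\label{quartic}
\int\tfrac12\kappa^2+P(\cos\theta-1)=c_*s^4+O(s^6),\qquad
c_*=\frac1{24}\int_0^1P\vartheta^4>0 .
\end{equation}

In Steps 1--4 we consider any sequence $h\to0$, $y\in\A^h$ such that
\begin{equation}\label{class}
I^h(y)\le\eps,\qquad J_0^h(y)\le\eps^4,\qquad m(y)/\eps\to\sigma\in(0,\infty).
\end{equation}
We take $s=m(y)$ and prove that
\begin{gather}
\E=O(\eps^4),\qquad
\liminf\eps^{-4}J_0^h(y)\ge\Lambda(\sigma):=c_*\sigma^4-C_*(\sigma^{3/4}+\sigma^{3/2}),
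\label{claim1}\\
\liminf\eps^{-4}T(y)\ge0,\label{claim2}
\end{gather}
where $C_*$ depends only on $W$.

\step1{Expansion of the energy}
By \eqref{gradY} we have $\E\le C(I^h(y)+s^2)\le C\eps$. Hence
Proposition~\ref{prop:red} applies with $\delta=\E^{1/2}+\eps^2$ and $r=\eps^{9/2}$.
Note that
\begin{equation}\label{scales}
h+s^3+sr^{1/2}=o(\delta),\qquad sr=o(h).
\end{equation}
From \eqref{mom}, \eqref{rot}, and part (b) of the proposition we obtain
\begin{gather*}
\delta\hat G_{11}=t\cdot\p_1d+O_1(\delta^2),\qquad
\delta\hat G_{22}=\p_2d_2+O_1(\delta^2),\qquad n\cdot d=O_1(\delta^2),\\
t\cdot d=-n\cdot\p_1z+O_1(\delta^2),\qquad
t\cdot\p_1z=-\tfrac12\delta^2(\p_1\zeta)^2+o_1(\delta^2).
\end{gather*}
Since $d=0$ on $\Gamma$, $\kappa(1)=0$, and $(\kappa t)'=-P\theta t+\kappa^2n$, an
integration by parts gives
$$
-\delta\int\kappa\hat G_{11}=\int P\theta\;n\cdot\p_1z+o(\delta^2).
$$
Writing $e_1=\cos\theta\,t-\sin\theta\,n$, we also find
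$$
\int P(\p_1\bar y_1-1)=\int P(\cos\theta-1)-\int P\sin\theta\;n\cdot\p_1z
-\frac{\delta^2}2\int P(\p_1\zeta)^2+o(\delta^2).
$$
The two terms containing $n\cdot\p_1z$ cancel up to $O(s^3\delta)=o(\delta^2)$.

To treat $\hat G_{22}$, let $f=d_2+\delta\p_2\zeta+Xn\cdot Xe_2$. By \eqref{mom},
\eqref{rot}, and (b), we have $\|f\|_{L^2}\le Cr\delta$ and
$\|f\|_{W^{1,2}}\le C\delta$. The trace inequality
$\|f\|_{L^2(\p S)}^2\le C\|f\|_{L^2}\|f\|_{W^{1,2}}$ shows that
$|\int\kappa\,\p_2f|\le Csr^{1/2}\delta=o(\delta^2)$. As
$\p_2(Xn\cdot Xe_2)=O_1(\delta^2)$, it follows that
$$
-\delta\int\kappa\hat G_{22}=\delta\int\kappa\,\p_{22}\zeta+o(\delta^2).
$$
Inserting these identities into (d) and using \eqref{quartic}, we arrive at
\begin{equation}\label{expansion}
J_0^h(y)\ge c_*s^4+\mathcal R-\frac{\delta^2}2\int P(\p_1\zeta)^2
+\nu\delta\int\kappa\,\p_{22}\zeta-o(\delta^2).
\end{equation}

\step2{The gain from the free edges}
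Let $\ell=(h/s)^{1/2}$. Choose $\chi\in C_c^\infty(S)$ with $0\le\chi\le1$ and
$|\nabla^2\chi|\le C\ell^{-2}$, equal to one at distance at least $\ell$ from $\p S$.
Then $|\int(1-\chi)\kappa\,\p_{22}\zeta|\le Cs\ell^{1/2}$ and
$\|\nabla^2\chi\|_{L^2}\le C\ell^{-3/2}$. Testing \eqref{gauss} with $\chi$ and using
(b), we get
$$
\Big|\int\kappa\,\p_{22}\zeta+\delta\int\chi\det\nabla^2\zeta\Big|
\le C\big(s\ell^{1/2}+(h+sr)\ell^{-3/2}+r\delta\ell^{-2}\big)+o(\delta).
$$
Here $s\ell^{1/2}=h\ell^{-3/2}=(s/\eps)^{3/4}\eps^2$, and $r\ell^{-2}=sr/h\to0$ by
\eqref{scales}. Thus \eqref{expansion} becomes
\begin{equation}\label{expansion2}
J_0^h(y)\ge c_*s^4+\mathcal D-C\sigma^{3/4}\eps^2\delta-o(\delta^2),
\end{equation}
where
$$
\mathcal D=\mathcal R-\delta^2\int\Big(\nu\chi\det\nabla^2\zeta+\tfrac12P(\p_1\zeta)^2\Big).
$$

\step3{Coercivity}
Let $\mathcal V$ be the space of all $f\in W^{2,2}(S)$ with $f=0$, $\nabla f=0$ on
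$\Gamma$ and $\int P\vartheta\,\p_1f=0$. By the definition of $g_*$, applied on each
line $x_2=\text{const}$, the form $\int|\nabla^2f|^2-P(\p_1f)^2$ is nonnegative on
$\mathcal V$. It vanishes only if $\p_{12}f=0$ and $\p_1f$ is a multiple of
$\vartheta$, that is, only for $f=0$. Since its second term is compact, it is
coercive on $\mathcal V$.

Suppose that $\zeta\rightharpoonup\zeta_\infty$ along a subsequence. By the choice of
$s$,
$$
\int P\vartheta\,\p_1z_3=s-\int_0^1P\vartheta\sin(s\vartheta)=O(s^3)=o(\delta),
$$
so $\zeta_\infty\in\mathcal V$. We now use the second entry in the definition of
$\mathcal R$, formula \eqref{q2}, and the strong convergence
$(1-\chi)\nabla^2\zeta_\infty\to0$ in $L^2$. This gives
\begin{align*}
\frac{2\mathcal D}{\delta^2}
&\ge\int|\nabla^2\zeta|^2+2\nu(1-\chi)\det\nabla^2\zeta-P(\p_1\zeta)^2\\
&\ge\int\Big(|\nabla^2\zeta_\infty|^2-P(\p_1\zeta_\infty)^2\Big)
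+(1-|\nu|)\int|\nabla^2(\zeta-\zeta_\infty)|^2-o(1).
\end{align*}
Hence $\mathcal D\ge c\delta^2\|\zeta\|^2_{W^{2,2}}-o(\delta^2)$ along the whole
sequence. The first entry in $\mathcal R$ gives
$\mathcal D\ge c\,\E-C\delta^2\|\zeta\|^2_{W^{2,2}}$. A convex combination of the two
bounds yields $\mathcal D\ge c_1\E-o(\delta^2)$, where $c_1>0$ depends only on $W$.
By \eqref{class} and \eqref{expansion2},
$$
\eps^4\ge J_0^h(y)\ge c_*s^4+c_1\E-C\sigma^{3/4}\eps^2(\E^{1/2}+\eps^2)-o(\E+\eps^4).
$$
Young's inequality now proves \eqref{claim1}.

\step4{The transverse load}
We now know that $\delta$ is comparable to $\eps^2$, so $\tau=\delta/s$ is comparable
to $\eps$. By (b), $(v_1,v_2)$ is $O(\eps)$ in $W^{1,2}$, and hence
$\zeta-v_3=(\cos\theta-1)v_3-\sin\theta\,v_1$ is $O(\eps^2)$ in $W^{1,2}$. Therefore
$$
\nabla v^T\nabla v=\nabla\zeta\otimes\nabla\zeta+O_1(\eps^2).
$$
Divide \eqref{gauss} by $s$ and use \eqref{weakdet}. As $(F_1+F_2)/s=O_1(\eps^4)$, we
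find that $\zeta$ satisfies \eqref{lockeq} with $k=\vartheta'$.

The third component of $u_s$ does not depend on $x_2$, so
$$
T(y)=\int\p_{22}\Phi\,\big(\cos\theta\;n\cdot z+\sin\theta\;t\cdot z\big).
$$
By \eqref{mom} and \eqref{rot} we have $L=O_1(\delta^2)$. The second identity in
\eqref{L} then shows that the term with $t\cdot z$ is $O(s\delta^2)=O(\eps^5)$. In the
other term we may replace $n\cdot z$ by $\delta\zeta$, with an error $O(r\delta)$. Put
$\phi=\Phi/\vartheta'\ge0$ and test \eqref{lockeq} with $\phi\cos\theta$. Since
$\cos\theta=1+O(\eps^2)$,
$$
T(y)=\delta\int\Phi\cos\theta\;\p_{22}\zeta+O(\eps^5)
=-\delta\tau\int\phi\det\nabla^2\zeta+O(\eps^5).
$$
As $\delta\tau^2=O(\eps^4)$, Lemma~\ref{lem:lock} gives \eqref{claim2}.

\step5{A competitor with negative energy}
Fix $f\in C^\infty([0,\infty))$ with $f=0$ on $[1,\infty)$ and $\int_0^1f''=1$. Fix
also a nonnegative $\varphi\in C_c^\infty(0,1)$, not identically zero, and so small
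that
$$
c_0:=\nu^2\Big(\int_0^1\vartheta'\varphi-\frac12\int_0^1\varphi^2\int_0^1(f'')^2\Big)>0 .
$$
This is the only place where we need $\nu\ne0$. For fixed $\sigma\in(0,1]$ let
$s=\sigma\eps$ and
$$
u=u_s+\omega n,\qquad
\omega=-\nu s\,\eps^4\varphi(x_1)\,f\big(\eps^{-2}(\tfrac12-x_2)\big).
$$
Then $\p_1u=(1-\kappa\omega)t+\p_1\omega\,n$ and $\p_2u=e_2+\p_2\omega\,n$. Outside a
layer of area $\eps^2$ we have $u=u_s$. In the layer, $\omega$ and its
$x_1$-derivatives are $O(\sigma\eps^5)$, and each $x_2$-derivative costs a factor
$\eps^{-2}$. The metric and the second fundamental form $A$ of $u$ thus satisfy there
$$
|\nabla u^T\nabla u-\Id|\le C\sigma^2\eps^6,\qquad
A=\diag(\kappa,\p_{22}\omega)+O_\infty(\eps^3).
$$
Proposition~\ref{prop:ansatz} applies with $M=C\eps$ and $M'=C/\eps$. It provides
$y\in\A^h$ with $\bar y=u_s+O_1(\eps^7)$ and
\begin{align*}
I^h(y)&\le\int\Big(\tfrac12\kappa^2+\nu\kappa\,\p_{22}\omega+\tfrac12(\p_{22}\omega)^2\Big)
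+C\sigma^4\eps^4+O(\eps^5)\\
&=\frac12\int\kappa^2+(C\sigma^4-c_0\sigma^2)\eps^4+O(\eps^5).
\end{align*}
Fix $\sigma=\sigma_0$ small enough. By \eqref{quartic} there is $c_2>0$ such that,
for small $h$,
\begin{equation}\label{comp}
J_0^h(y)\le-3c_2\eps^4,\quad T(y)=o(\eps^4),\quad
m(y)=\sigma_0\eps+o(\eps),\quad I^h(y)=O(\eps^2).
\end{equation}

\step6{The local minimizers}
Choose $0<\sigma_-<\sigma_0<\sigma_+$ with $\Lambda(\sigma_\pm)>-c_2$, and let
$$
\mathcal K^h=\{y\in\A^h:\ \sigma_-\eps\le m(y)\le\sigma_+\eps,\ \
I^h(y)\le\eps,\ \ J_0^h(y)\le\eps^4\}.
$$
This set is bounded and sequentially weakly closed in $W^{1,2}$. For small $h$ it
contains the deformation in \eqref{comp}. Hence $J^h$ attains its minimum on
$\mathcal K^h$ at some $y^{(h)}$, and $J^h(y^{(h)})\le-2c_2\eps^4$.

Every sequence $h\to0$ has a subsequence along which $y^{(h)}$ satisfies
\eqref{class} for some $\sigma\in[\sigma_-,\sigma_+]$. Along it, \eqref{claim2} gives
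$\limsup\eps^{-4}J_0^h(y^{(h)})\le-2c_2$. By \eqref{claim1} we get
$\Lambda(\sigma)\le-2c_2$, so $\sigma\ne\sigma_\pm$. Moreover $\delta=O(\eps^2)$, and
thus $\|\bar y^{(h)}-u_s\|_{W^{1,2}}=O(\eps^2)$. This implies \eqref{amp} with
$s_h=m(y^{(h)})$, and also
$I^h(y^{(h)})=J_0^h(y^{(h)})+O(\eps^2)\le C\eps^2$. By \eqref{dec}, $y^{(h)}\to\iota$ in
$W^{1,2}$. Since the sequence was arbitrary, these statements hold for the whole
family.

In particular, for small $h$ all the inequalities defining $\mathcal K^h$ are strict
at $y^{(h)}$. Fix such an $h$, and suppose that $y\in\A^h$ satisfies
$J^h(y)<J^h(y^{(h)})$. The functionals $m$, $J^h-I^h$, and $J^h-J_0^h$ are continuous
in $L^2$. If $y$ were close enough to $y^{(h)}$ in $L^2$, it would therefore belong to
$\mathcal K^h$, which is impossible. Thus $y^{(h)}$ is a local minimizer, and by
\eqref{H3} it is stationary.

Finally, take the family $w_\tau$ from Step~2 of Section~\ref{sec:sym}, with
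$w_0=\iota$ and $l=1$. Its bending energy and the work of the weight are both
$O(\tau^2)$. Hence \eqref{slope} holds, and $\iota$ is not stationary for $J_2$.
\end{proof}

\section{Auxiliary results}\label{sec:aux}

Three items remain: the upper bound used in both proofs, the existence of
admissible stored energies, and Lemma~\ref{lem:lock}. The upper bound is the usual
ansatz of \cite{FJM02}, with explicit errors.

\begin{proposition}\label{prop:ansatz}
Let $u\in C^\infty(\overline S;\R^3)$ be an immersion with $u=\iota$ and
$\nabla u=\nabla\iota$ on $\Gamma$. Let $N$ be its unit normal, $A=N\cdot\nabla^2u$,
and $E=\nabla u^T\nabla u-\Id$. Suppose that $|A|+|E|/h\le M$ and $|\nabla A|\le M'$,
where $hM'\le M\le M_0$. Then
$$
y=u+hx_3N+\tfrac\gamma2h^2x_3^2\min\{x_1/h,1\}(\tr A)N
$$
belongs to $\A^h$, and for $h\le h_0$
$$
I^h(y)\le\frac12\int q_2(A)+\frac C{h^2}\int|E|^2+ChM(M+M').
$$
Here $h_0$ and $C$ depend only on $M_0$ and $W$.
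\end{proposition}

\begin{proof}
We have $|\nabla N|\le CM$ and $\p_iN\cdot\p_ju=-A_{ij}$. Hence $\det\nabla_hy>0$, and
the strain $Z=\frac12(\nabla_hy^T\nabla_hy-\Id)$ is $O(hM)$ everywhere. On $\{x_1>h\}$,
$$
Z=\diag\big(\tfrac12E-hx_3A,\ \gamma hx_3\tr A\big)+O\big(h^2(M^2+M')\big).
$$
By \eqref{H1} and \eqref{H3}, $W(\nabla_hy)=\frac12q_3(Z)+O(|Z|^3)$. The mixed term
between $E$ and $A$ is odd in $x_3$, and the set $\{x_1<h\}$ contributes at most
$ChM^2$ to $I^h$. The estimate follows from \eqref{q2}.
\end{proof}

The next construction combines known arguments on quasiconvex envelopes
\cite{Zh,BKK,CDKM}.

\begin{proposition}\label{prop:W}
For all $\lambda,\mu>0$ there is a function $W$ with these Lam\'e constants which
satisfies \eqref{H1}--\eqref{H4}.
\end{proposition}

\begin{proof}
Using a cutoff function of $|F|$, let $W_0$ interpolate between
$\frac\mu4|F^TF-\Id|^2+\frac\lambda2(\det F-1)^2$ for $|F|\le2$ and $|F|^2$ for
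$|F|\ge3$. It satisfies \eqref{H1} and \eqref{H2}, has the given Lam\'e constants, and
has bounded second and third derivatives. Let
$$
W(F)=\inf\Big\{\int_DW_0(F+\nabla\psi):\ \psi\in W_0^{1,\infty}(D;\R^3)\Big\},\qquad
D=(0,1)^3,
$$
be its quasiconvex envelope. Then \eqref{H1} and \eqref{H4} hold. The rigidity theorem
gives
$$
\int_DW_0(F+\nabla\psi)\ge c\dist^2(F,SO(3))+c\int_D|\nabla\psi|^2,
$$
and hence \eqref{H2}. By Taylor's formula,
$$
W_0(\Id+U+V)\ge W_0(\Id+U)+DW_0(\Id+U):V+W_0(\Id+V)-C|U||V|^2 .
$$
Take $V=\nabla\psi$, integrate, and use the preceding inequality with $F=\Id$. It
follows that $W=W_0$ near $\Id$, and so near $SO(3)$. Finally, $W-C|F|^2$ is an infimum
of concave functions for large $C$, while $W$ is convex in each entry of $F$. The matrix
of measures $2C\,\Id-D^2W$ is therefore positive semidefinite, with diagonal entries at
most $2C$. Thus $D^2W\in L^\infty$, and \eqref{H3} holds.
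\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lock}]
It is enough to consider a sequence $\tau\to0$ along which
$\int\phi\det\nabla^2\zeta\ge0$, and to show that this integral is $o(\tau)$. Let $K$ be
the projection of $\supp\phi$ onto the $x_1$-axis. Choose an open interval
$I\Subset(-\frac12,\frac12)$ with $\supp\phi\subset K{\times}I$, and an open rectangle
$S_1$ with $K{\times}\overline I\subset S_1\Subset S$.

\step1{Removing the part which is affine in $x_2$}
Fix $\varrho\in C_c^\infty(I)$ with integral one. For a function $f$ of $x_2$, let
$\Pi f=f-a-x_2b$, where the numbers $a,b$ are determined by
$\int\varrho\,\Pi f\,dx_2=\int\varrho'\,\Pi f\,dx_2=0$. On any bounded interval
containing $I$ we have
\begin{gather}
\|\Pi f\|_{L^2}\le C\|f\|_{L^2},\qquad
\|\Pi f\|_{W^{1,2}}\le C\min\{\|f'\|_{L^2},\|f''\|_{L^1}\},\label{Pi1}\\
\|\Pi f\|_{L^2}\le C(\|f_0\|_{L^1}+\|f_1\|_{L^1})\quad\text{if }f''=f_0+f_1'.\label{Pi2}
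\end{gather}
Applying $\Pi$ for each $x_1$, we write
$$
\zeta=a(x_1)+x_2b(x_1)+\omega,\qquad\omega=\Pi\zeta,\qquad\psi=\p_2\omega .
$$
Then $a$, $b$, and $\omega$ are bounded in $W^{2,2}$, and $\Pi(k\zeta)=k\omega$. The
Hessian determinant of $\zeta-\omega$ is $-(b')^2$. Since cofactor matrices of Hessians
are divergence free,
\begin{equation}\label{sign}
\int\phi\det\nabla^2\zeta+\int\phi\,(b')^2
=\int\omega\,\nabla^2\phi:\cof\nabla^2\big(\zeta-\tfrac12\omega\big)
\le C\|\omega\|_{L^2(K\times I)} .
\end{equation}
It remains to prove that the right-hand side is $o(\tau)$.

\step2{A first estimate}
Let $f_\eta$ denote convolution with a radial mollifier at scale $\eta$. Let
$\|\cdot\|_*$ be the norm which is $L^1$ in $x_2$ and then $L^2$ in $x_1$. By
Minkowski's inequality,
\begin{equation}\label{young}
\|\nabla^jf_\eta\|_*\le C\eta^{-j-1/2}\|f\|_{L^1},
\end{equation}
where the norm on the right is taken over the $\eta$-neighbourhood of the set used on
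the left. We split $k\zeta$ into $k\zeta-(k\zeta)_\eta$ and $(k\zeta)_\eta$. By
\eqref{Pi1}, \eqref{lockeq}, and \eqref{young}, with all norms over $S_1$,
\begin{align*}
\|\omega\|_{L^2}+\|\psi\|_{L^2}
&\le C\|\p_2(k\zeta-(k\zeta)_\eta)\|_{L^2}+C\|\p_{22}(k\zeta)_\eta\|_*\\
&\le C\big(\eta+\tau\eta^{-1/2}+\tau^3\eta^{-5/2}\big).
\end{align*}
The choice $\eta=\tau^{2/3}$ gives
\begin{equation}\label{first}
\|\omega\|_{L^2(S_1)}+\|\psi\|_{L^2(S_1)}\le C\tau^{2/3}.
\end{equation}
By \eqref{sign} and our sign assumption, $\int\phi\,(b')^2\to0$. The functions $b'$ are
bounded in $W^{1,2}(0,1)$, hence equicontinuous, and every uniform limit vanishes on $K$.
It follows that
\begin{equation}\label{bsmall}
\sup\{|b'(x_1)|:\ \dist(x_1,K)\le\eta\}\to0\qquad\text{as }\tau,\eta\to0 .
\end{equation}

\step3{The improved estimate}
We have $\p_{22}\zeta=\p_2\psi$ and $\p_{12}\zeta=b'+\p_1\psi$. A direct computation for
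smooth $\zeta$, followed by approximation in $W^{2,2}$, gives
$$
\det\nabla^2\zeta=-(b')^2+b''\psi-2\p_1(b'\psi)-\tfrac12\p_{11}(\psi^2)
+\p_2(\psi\,\p_{11}\zeta)\quad\text{in }\mathcal D'(S).
$$
By \eqref{first}, the products $b''\psi$ and $\psi\,\p_{11}\zeta$ are $O_1(\tau^{2/3})$ on
$S_1$, while $b'\psi=O_2(\tau^{2/3})$ and $\psi^2=O_1(\tau^{4/3})$ there. Insert the
identity into \eqref{lockeq} and mollify. We obtain
$\p_{22}(k\zeta)_\eta=f_0+\p_2f_1$, with $f_1=-\tau(\psi\,\p_{11}\zeta)_\eta$. By
\eqref{young}, \eqref{bsmall}, and the bound
$\|\nabla f_\eta\|_{L^2}\le C\eta^{-1}\|f\|_{L^2}$, we have on $K{\times}I$
$$
\|f_0\|_*+\|f_1\|_*
\le C\tau\big(o(1)+\eta^{-1}\tau^{2/3}+\eta^{-5/2}\tau^{4/3}+\eta^{-5/2}\tau^2\big).
$$
Since the mollifier is radial, $\|k\zeta-(k\zeta)_\eta\|_{L^2(K\times I)}\le C\eta^2$.
We now take $\eta=\tau^{13/25}$. Then \eqref{Pi1} and \eqref{Pi2} give
$$
\|\omega\|_{L^2(K\times I)}
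\le C\tau\big(\tau^{1/25}+o(1)+\tau^{11/75}+\tau^{1/30}+\tau^{7/10}\big)=o(\tau).
$$
Together with \eqref{sign}, this proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKK} J.M. Ball, B. Kirchheim, J. Kristensen, Regularity of quasiconvex
envelopes, {\em Calc. Var. Partial Differential Equations} 11 (2000), 333--359.

\bibitem{CDKM} S. Conti, G. Dolzmann, B. Kirchheim, S. M\"uller, Sufficient conditions
for the validity of the Cauchy--Born rule close to $SO(n)$, {\em J. Eur. Math. Soc.} 8
(2006), 515--530.

\bibitem{ESK} E. Efrati, E. Sharon, R. Kupferman, Buckling transition and boundary layer
in non-Euclidean plates, {\em Phys. Rev. E} 80 (2009), 016602.

\bibitem{FJM02} G. Friesecke, R.D. James, S. M\"uller, A theorem on geometric rigidity and
the derivation of nonlinear plate theory from three-dimensional elasticity, {\em Comm.
Pure Appl. Math.} 55 (2002), 1461--1506.

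\bibitem{FJM06} G. Friesecke, R.D. James, S. M\"uller, A hierarchy of plate models derived
from nonlinear elasticity by Gamma-convergence, {\em Arch. Ration. Mech. Anal.} 180
(2006), 183--236.

\bibitem{Gr} A.G. Greenhill, Determination of the greatest height consistent with
stability that a vertical pole or mast can be made, and of the greatest height to which a
tree of given proportions can grow, {\em Proc. Cambridge Philos. Soc.} 4 (1881), 65--73.

\bibitem{Ho13} P. Hornung, Continuation of infinitesimal bendings on developable surfaces
and equilibrium equations for nonlinear bending theory of plates, {\em Comm. Partial
Differential Equations} 38 (2013), 1368--1408.

\bibitem{Ho14} P. Hornung, Nonlinear bending theories for non Euclidean plates,
arXiv:1411.0702.

\bibitem{HRS} P. Hornung, M. Rumpf, S. Simon, On material optimisation for nonlinearly
elastic plates and shells, arXiv:2002.12615.

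\bibitem{Ki} B. Kirchheim, {\em Geometry and rigidity of microstructures}, Habilitation
thesis, Leipzig, 2001.

\bibitem{La} H. Lamb, On the flexure of a flat elastic spring, {\em Philos. Mag.} 31
(1891), 182--188.

\bibitem{Le} M. Lewicka, A note on convergence of low energy critical points of nonlinear
elasticity functionals, for thin shells of arbitrary geometry, {\em ESAIM Control Optim.
Calc. Var.} 17 (2011), 493--505.

\bibitem{LL} M. Lewicka, H. Li, Convergence of equilibria for incompressible elastic
plates in the von K\'arm\'an regime, arXiv:1211.3942.

\bibitem{Mi} A. Mielke, On Saint-Venant's problem for an elastic strip, {\em Proc. Roy.
Soc. Edinburgh Sect. A} 110 (1988), 161--181.

\bibitem{Mo} R. Monneau, Justification of the nonlinear Kirchhoff--Love theory of plates
as the application of a new singular inverse method, {\em Arch. Ration. Mech. Anal.} 169
(2003), 1--34.

\bibitem{MM} M.G. Mora, S. M\"uller, Convergence of equilibria of three-dimensional thin
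elastic beams, {\em Proc. Roy. Soc. Edinburgh Sect. A} 138 (2008), 873--896.

\bibitem{MMS} M.G. Mora, S. M\"uller, M.G. Schultz, Convergence of equilibria of planar
thin elastic beams, {\em Indiana Univ. Math. J.} 56 (2007), 2413--2438.

\bibitem{MS} M.G. Mora, L. Scardia, Convergence of equilibria of thin elastic plates under
physical growth conditions for the energy density, {\em J. Differential Equations} 252
(2012), 35--55.

\bibitem{MP} S. M\"uller, M.R. Pakzad, Convergence of equilibria of thin elastic plates:
the von K\'arm\'an case, {\em Comm. Partial Differential Equations} 33 (2008), 1018--1032.

\bibitem{Pak} M.R. Pakzad, On the Sobolev space of isometric immersions, {\em J.
Differential Geom.} 66 (2004), 47--69.

\bibitem{Pal} R.S. Palais, The principle of symmetric criticality, {\em Comm. Math. Phys.}
69 (1979), 19--30.

\bibitem{Pi} V. Pini et al., How two-dimensional bending can extraordinarily stiffen thin
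sheets, arXiv:1606.02709.

\bibitem{TBNV} M. Taffetani, F. Box, A. Neveu, D. Vella, Limitations of curvature-induced
rigidity: how a curved strip buckles under gravity, arXiv:1907.09414.

\bibitem{Zh} K. Zhang, Quasiconvex functions, $SO(n)$ and two elastic wells, {\em Ann.
Inst. H. Poincar\'e Anal. Non Lin\'eaire} 14 (1997), 759--785.

\end{thebibliography}

\end{document}
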